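# Optimal Gaussian approximation for randomized incomplete $U$-statistics in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a $d$-dimensional incomplete $U$-statistic built from $n$ observations and about $N$ randomly chosen kernel evaluations, and put $m=n\wedge N$. For non-degenerate kernels with sub-exponential norm at most $D$, Chen and Kato bounded the error of Gaussian approximation on hyperrectangles by $\{D^2\log^7(dn)/m\}^{1/6}$. We improve this to $D(\log m)\log^{3/2}(dm)/\sqrt m$, and remove the factor $\log m$ for kernels bounded by $D$. Both rates are optimal up to constants when $d$ is at least a power of $m$. The bounds place no restriction on correlations and extend to kernels with any pattern of degeneracy. The proof includes a new bound for sums of independent vectors, which confirms a recent conjecture of Chernozhukov, Chetverikov, Kato and Koike in this range of dimensions.

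## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. with law $P$, and let $h$ be a symmetric $\mathbb R^d$-valued kernel of fixed order $r\ge2$ with mean $\theta$. Write $I$ for the family of $r$-element subsets of $\{1,\dots,n\}$ and $h_\iota=h((X_i)_{i\in\iota})$. The $U$-statistic
$$U_n=|I|^{-1}\sum_{\iota\in I}h_\iota$$
needs order $n^r$ kernel evaluations. Its randomized incomplete version $U'_{n,N}$ needs only about $N$.

Put $m=n\wedge N$. The main theorem of Chen and Kato [4, Theorem 3.1] concerns non-degenerate kernels whose coordinates have sub-exponential norm at most $D$. It states that the law of $U'_{n,N}-\theta$ is within $C\{D^2\log^7(dn)/m\}^{1/6}$ of a Gaussian law, uniformly on hyperrectangles. We determine the worst-case size of this error when $d$ is at least a power of $m$. It is of order
$$\frac{D(\log m)\log^{3/2}(dm)}{\sqrt m}\ \text{ for sub-exponential kernels},\qquad \frac{D\log^{3/2}(dm)}{\sqrt m}\ \text{ for bounded kernels}.$$

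There are two obstacles. First, these rates were not known even for sums of independent vectors with unrestricted covariance. Second, given the data, the sampling noise has a random covariance matrix. The general Gaussian comparison inequality [7] replaces this matrix by its mean at a cost of order $n^{-1/4}$, up to logarithms. We address the two obstacles in Theorem 4.1 and Proposition 4.2.

### 1.1. Existing literature

Univariate limit theory for incomplete $U$-statistics is developed in [13], and univariate Berry–Esseen bounds in [14]. In high dimensions, the results of [4] were extended to growing order [18] and to mixed degeneracy [19], still with exponent $1/6$. Complete $U$-statistics that may be degenerate are treated in [12, 3].

For independent sums with unrestricted covariance, the exponent was improved from $1/6$ [6] to $1/4$ [7] and $1/3$ [10]. It reached $1/2$, up to logarithms, in the work of Lopes and Masini [15] and of Chernozhukov, Chetverikov, Kato and Koike [8]. Suppose the summands are bounded by $\delta$, the sum has unit variances, and $Z$ is the approximating Gaussian vector. Then [8, Theorem 1] gives the error bound
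$$C\delta\,(\mathbb E|Z|_\infty)\log(ed)\Big\{1+\log_+\frac1{\delta\sqrt{\log(ed)}}\Big\}^{1/2},\tag{1.1}$$
and the authors conjecture that the last factor can be removed. Such factors have been removed under eigenvalue conditions [2], following [9], and under a pairwise correlation gap [8]. A Gaussian comparison with nearly linear error is proved in [15]. Its application there to sample covariances assumes that differences of coordinates are sub-Gaussian relative to their own variances. We make no such assumption.

Several of our tools come from this literature. The form $M_j$ below is a smoothed version of the facet sensitivity of [15], which also exploits log-concavity of facet measures. Lemmas A.5 and A.6 adapt Nazarov's argument [16], and related facet, ridge and thin-layer estimates appear in [10, 15, 8]. Recursive control of boundary probabilities is used in [9, 15]. Truncation at a logarithmic level follows [8], and lower bounds for sums are given in [9, 8]. The main new ingredients are the implicit shift (A.8) and the stability argument behind Proposition 4.2.

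### 1.2. Organization

Section 2 describes the sampling schemes, and Section 3 states the main results. Section 4 gives the two general bounds on which they rest. Section 5 lists what remains open. Proofs are in the Appendix.

### 1.3. Notation

Inequalities between vectors are coordinatewise, $\max x=\max_jx_j$, and $\mathbf 1=(1,\dots,1)^T$. We write $\partial_v$ for the derivative in direction $v$. For symmetric matrices, $B[v,w]=v^TBw$, $B[v]=B[v,v]$ and $\langle A,B\rangle=\operatorname{tr}(AB)$. Also $\|\xi\|_{\psi_1}=\inf\{t>0:\mathbb Ee^{|\xi|/t}\le2\}$.

We put $G_V=V^{1/2}z$, where $z$ is standard Gaussian and independent of everything else. The matrix $V$ may be random. Let $\rho(T,T')$ be the supremum of $|\mathbb P(T\in R)-\mathbb P(T'\in R)|$ over hyperrectangles $R$, and let $\rho_0$ be the same supremum over orthants $\{x\le y\}$. Then $\rho(T,T')=\rho_0((T,-T),(T',-T'))$. Finally,
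$$\omega(T,w)=\sup_{y\in\mathbb R^d}\mathbb P\{0<\max(T-y)\le w\}.$$
Constants $c,C$ depend only on $r$ unless stated otherwise. They are absolute in statements that do not involve $r$.

## 2. Randomized incomplete $U$-statistics

We use the two schemes of [4], with $3\le N\le|I|/2$ and $d\ge3$. In each, the weights $Z_\iota$ are independent of the data, and
$$U'_{n,N}=\hat N^{-1}\sum_{\iota\in I}Z_\iota h_\iota,\qquad \hat N=\sum_{\iota\in I}Z_\iota .$$

- **Bernoulli sampling.** The $Z_\iota$ are i.i.d. Bernoulli with mean $p_n=N/|I|$. We set $U'_{n,N}=0$ if $\hat N=0$.
- **Sampling with replacement.** $Z_\iota$ counts the occurrences of $\iota$ among $N$ independent uniform draws from $I$.

All results below hold for both schemes.

## 3. Gaussian approximations

Let $g(x)=\mathbb Eh(x,X_2,\dots,X_r)$. Let $\Gamma_g$ and $\Gamma_h$ be the covariance matrices of $g(X_1)$ and $h(X_1,\dots,X_r)$, and define
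$$\Sigma_n=\frac{r^2}n\Gamma_g+\frac1N\Gamma_h,\qquad s_n^2=\min_j\Sigma_{n,jj}.$$
Up to the scaling by $\sqrt n$, $N(0,\Sigma_n)$ is the approximating law of [4]. We refer to the following conditions, each required for all $j$. All but the first come from [4].

- (B) $|h_j|\le D$.
- (C1) $\mathbb E|h_j|^{2+k}\le D^k$ for $k=1,2$.
- (C2) $\|h_j\|_{\psi_1}\le D$.
- (C3-ND) $\Gamma_{g,jj}\ge\underline\sigma^2$.
- (C3-D) $\Gamma_{h,jj}\ge\underline\sigma^2$.

**Theorem 3.1 (Gaussian approximation).** *Suppose that $s_n>0$. Then $\rho(U'_{n,N}-\theta,G_{\Sigma_n})\le C\varpi$, where*
$$\varpi=\frac{D\log^{3/2}(dm)}{m\,s_n}\ \text{ under (B)},\qquad \varpi=\frac{D(\log m)\log^{3/2}(dm)}{m\,s_n}\ \text{ under (C2)}.\tag{3.1}$$

Condition (C1) is not needed. Since $\Gamma_h\succeq r\Gamma_g$, Condition (C3-ND) gives $s_n\ge\underline\sigma/\sqrt m$. Condition (C3-D) gives $s_n\ge\underline\sigma/\sqrt N$. This proves the following corollary.

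**Corollary 3.2.** *Under (C2) and (C3-ND),*
$$\rho(U'_{n,N}-\theta,G_{\Sigma_n})\le\frac{CD(\log m)\log^{3/2}(dm)}{\underline\sigma\sqrt m}.$$
*Under (C2) and (C3-D), the same bound holds with $m^{-1/2}$ replaced by $N^{-1/2}+N^{1/2}/n$. Under (B), the factor $\log m$ can be dropped from both bounds.*

**Remark 3.1 (Range of dimensions).** For fixed $D$ and $\underline\sigma$, the bound in [4] vanishes when $\log(dn)=o(m^{1/7})$. The first bound of Corollary 3.2 vanishes when $\log d=o(m^{1/3}/\log^{2/3}m)$, or when $\log d=o(m^{1/3})$ under (B). The second bound gives the same rate for $N\asymp n$, whichever coordinates are degenerate.

The next theorem shows that no factor in (3.1) can be improved.

**Theorem 3.3 (Lower bounds).** *Fix $\gamma>0$. There are $c,C>0$, depending only on $r$ and $\gamma$, with the following property. Let $d\ge m^\gamma$, $D\ge C$, $\mu\in[0,1]$ and*
$$s^2=r^2\mu^2/n+(r\mu^2+1)/N.$$
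*Choose one of (B) and (C2), and let $\varpi$ be the corresponding quantity in (3.1) with $s_n=s$. If $\varpi\le c$, then some $P$ and $h$ satisfy the chosen condition, (C1), $s_n=s$ and $\min_j\Gamma_{g,jj}\ge\mu^2$, while*
$$\rho(U'_{n,N}-\theta,G_{\Sigma_n})\ge c\varpi.$$

With $\mu=1$, these examples satisfy all the hypotheses of [4, Theorem 3.1].

When every coordinate is degenerate, larger budgets are allowed. We call $h$ degenerate of order $k-1$ if integrating out $r-k+1$ of its arguments gives the constant $\theta$.

**Theorem 3.4 (Gaussian approximation under degeneracy).** *Let $h$ be degenerate of order $k-1$, where $2\le k\le r$. Under (B) and (C3-D),*
$$\rho(U'_{n,N}-\theta,G_{\Gamma_h/N})\le C\Big\{\frac{D\log^{3/2}(dn)}{\underline\sigma\sqrt m}+\frac{N\log^{k+1}(dn)}{n^k}\Big\}.$$
*Under (C2) in place of (B), the bound holds with $D$ replaced by $D\log(dn)$.*

The corresponding bound in [4] contains $(ND^2\log^{k+3}d/n^k)^{1/4}$, together with terms of exponent $1/6$. Theorem 3.4 gives the rate $n^{-1/2}$, up to logarithms, throughout $n\le N\le n^{k-1/2}$.

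## 4. Independent sums and random covariance matrices

**Theorem 4.1 (Independent sums).** *Let $\xi_1,\dots,\xi_n$ be independent centered vectors in $\mathbb R^d$ with $|\xi_i|_\infty\le\delta\le1$. Suppose that $W=\sum_i\xi_i$ has unit variances, and let $Z$ be centered Gaussian with the same covariance. Then*
$$\rho(W,Z)\le C\delta\,(\mathbb E|Z|_\infty)\log(ed/\delta).$$

If $d\ge\delta^{-\gamma}$ for a fixed $\gamma>0$, this is (1.1) without its last factor, as conjectured in [8].

The idea of the proof is as follows. Along the usual interpolation, the error at time $t$ is controlled by a Fisher information and a Laplacian term. Their pointwise bounds have order $1/t$, which integrates to a logarithm. We shift each coordinate by a small multiple of the logarithm of its own boundary weight. This creates a Fisher information term whose sign we can choose, and which absorbs the first error. Stein's identity for $W$ reduces the Laplacian term to order $t^{-1/2}$.

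We use Theorem 4.1 in the following form. Let $T$ be a sum of independent centered vectors bounded by $\delta$, plus an independent centered Gaussian vector. If the variances of $T$ are at least $s^2$, then for every $x\ge\delta/s$,
$$\rho(T,G_{\operatorname{Cov}T})\le Cx\sqrt{\log(2d)}\,\log(e+d/x).\tag{4.1}$$
To see this, rescale the coordinates and write the Gaussian vector as a weak limit of sums of small bounded vectors with the same total covariance.

**Proposition 4.2 (Random covariance).** *Let $X_1,\dots,X_n$ be independent. Let $\hat V=\sum_\alpha v_\alpha v_\alpha^T$ be a finite sum, where $v_\alpha$ is a function of $(X_i)_{i\in J_\alpha}$, $J_\alpha\neq\emptyset$, and $|v_\alpha|_\infty\le b_\alpha$. Put $V=\mathbb E\hat V$. Let $A$ be a vector-valued function of the sample, and let $A_\alpha$ be a function of $(X_i)_{i\notin J_\alpha}$. Suppose that, for some $\delta,\omega_0>0$ and $L\ge1\vee\log(2d)$:*

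*(a) $\sum_{\alpha':J_{\alpha'}\cap J_\alpha\ne\emptyset}b_{\alpha'}^2\le\delta^2$ for every $\alpha$;*

*(b) $\omega(A+G_{tV},\delta L)\le\omega_0/t$ for every $t\in(0,1]$.*

*Then, with $b=\delta^{-2}\sum_\alpha b_\alpha^2\,\mathbb P(|A-A_\alpha|_\infty>\delta)$,*
$$\rho_0(A+G_{\hat V},A+G_V)\le C(\omega_0+e^{-L}+b).$$

The shift $A$ may depend on the same data as $\hat V$, and no relative closeness of $\hat V$ to $V$ is required.

## 5. Discussions

Theorems 3.1 and 3.3 determine the worst-case error when $d\ge m^\gamma$. We have not shown that $\log(dm)$ can be replaced by $\log d$ for smaller dimensions. Likewise, the conjecture of [8] remains open when $\log d=o(\log(1/\delta))$, and (1.1) is better than Theorem 4.1 when $\log d=o(\sqrt{\log(1/\delta)})$.

We do not claim that the power of the logarithm in the last term of Theorem 3.4 is optimal. Proposition 4.2 compares unconditional laws, so sharp rates for the bootstrap methods of [4] require a further argument.

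## Appendix A. Proofs

By passing from $T$ to $(T,-T)$, it suffices to prove the upper bounds for $\rho_0$. We assume throughout those proofs that the coordinates have been doubled in this way.

### A.1. Preliminary lemmas

The first lemma is the anti-concentration bound of [16, 5], with its usual proof.

**Lemma A.1.** *If $Z$ is centered Gaussian with unit variances, then $\omega(Z,w)\le w\,\mathbb E|Z|_\infty$. If $Y$ is centered Gaussian with variances at least $s^2$, then $\omega(Y,w)\le w\sqrt{2\log(2d)}/s$. Consequently, for all $T,T'$,*
$$\rho_0(T,Y)\le\rho_0(T',Y)+w\sqrt{2\log(2d)}/s+\mathbb P(|T-T'|_\infty>w).\tag{A.1}$$

*Proof.* By approximation, assume a nonsingular covariance. Let $\phi$ be the standard normal density. The density of $\max(Z-y)$ at $0$ is $\sum_j\phi(y_j)P_j(0)$, where
$$P_j(u)=\mathbb P(Z\le y+u\mathbf 1\mid Z_j=y_j+u).$$
Each $P_j$ is nondecreasing, because correlations are at most one. Also $\phi(y_j)\le\int_{y_j}^\infty|z|\phi(z)\,dz$. Hence the $j$th term is at most $\mathbb E[|Z_j|1\{j\text{ maximizes }Z-y\}]$. Sum over $j$. The remaining claims follow by rescaling and monotonicity. ∎

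**Lemma A.2.** *Let $\psi$ be a real symmetric kernel of order at most $r$, with $|\psi|\le B$ and $\mathbb E\psi^2\le\sigma^2$. Suppose that its Hoeffding components of order less than $l$ vanish, including the mean, where $l\ge1$. Then its $U$-statistic satisfies, for $0<x\le n$,*
$$\mathbb P\big[|U_n(\psi)|>C\{\sigma(x/n)^{l/2}+B(x/n)^{(l+1)/2}\}\big]\le Ce^{-x}.$$

For a canonical kernel of order $l$, this is the Bernstein inequality of Arcones and Giné [1, Proposition 2.3(c)]. The stated form follows by applying it to each Hoeffding component.

**A smooth indicator.** Fix $\beta>0$ and $L\ge1\vee\log(2d)$. Put $a=1/L$ and $\epsilon=L/\beta$. Give every vector a zeroth coordinate equal to $0$, and define
$$f(x)=\Big(\sum_{k=0}^de^{\beta x_k}\Big)^{-a},\quad \pi_k(x)=\frac{e^{\beta x_k}}{\sum_{l=0}^de^{\beta x_l}},\quad q_j=-\partial_jf=\frac{f\pi_j}\epsilon,\quad q=\sum_{j=1}^dq_j .$$
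Thus $q=-\partial_{\mathbf 1}f\le\beta$. With $\bar v=\sum_{k=0}^d\pi_kv_k$ and $H[v]=\beta^2\sum_{k=0}^d\pi_k(v_k-\bar v)^2$, we have
$$\partial_v\log q_j=\beta\{v_j-(1+a)\bar v\},\qquad \partial_v^2\log q_j=-(1+a)H[v].\tag{A.2}$$

Let $\Theta$ be Gamma$(a,1)$ and $E_0,\dots,E_d$ standard exponential, all independent. Then $f(x)=\mathbb P(x+\zeta\le0)$ with $\zeta_j=\beta^{-1}\log(\Theta/E_j)$. Also, $\pi_j(x)$ is the probability that $j$ maximizes $\beta x_k-\log E_k$ over $0\le k\le d$. Using independent copies for the two factors, we see that $\epsilon q_j$ is a mixture of indicators of polyhedra with at most $2d$ facets.

Define
$$Q(T)=\sup_y\mathbb Eq(T-y),\qquad \Delta(T,T')=\sup_y|\mathbb Ef(T-y)-\mathbb Ef(T'-y)|.$$

**Lemma A.3 (Smoothing).** *We have $\epsilon q(x)\le2\{f(x)-f(x+\epsilon\mathbf 1)\}$, and hence $\epsilon Q(T)\le2\omega(T,\epsilon)$. Moreover,*
$$\epsilon Q(T)\le2\epsilon Q(T')+4\Delta(T,T'),\qquad \rho_0(T,T')\le25\Delta(T,T')+18\epsilon Q(T').\tag{A.3}$$

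*Proof.* Put $\Xi=\sum_{j\ge1}e^{\beta x_j}$, so that $\epsilon q=f\Xi/(1+\Xi)$. Then $q(x+t\mathbf 1)\ge e^{-t/\epsilon}q(x)$ for $t\ge0$. Integrating over $[0,\epsilon]$ gives the first claim. This implies the bound on $Q(T)$ and the first inequality in (A.3).

If $x\not\le0$, then $\Xi>1$ and $f\le2\epsilon q$. If $x\le0$, then $f\ge e^{-1}$ and $1-f\le1\wedge\Xi\le2e\,\epsilon q$. Thus $|f(x)-1\{x\le0\}|\le6\epsilon q(x)$, which gives the second inequality in (A.3). ∎

For a deterministic $V\succeq0$, write $\psi^V(x)=\mathbb E\psi(x+G_V)$. Define the quadratic forms
$$I_j^V[v]=\frac{(\partial_vq_j^V)^2}{q_j^V},\qquad M_j^V[v]=2I_j^V[v]-\partial_v^2q_j^V=I_j^V[v]-q_j^V\,\partial_v^2\log q_j^V .$$
Let $I^V$ and $M^V$ be their sums over $j$. Prékopa's theorem [17] states that marginals of log-concave functions are log-concave. Hence $q_j^V$ is log-concave, so
$$I_j^V[v]\le M_j^V[v],\qquad |\partial_v^2q_j^V|\le M_j^V[v].$$

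By Cauchy–Schwarz, the form $M_j$ of a mixture is at most the mixture of the forms. Combining this with (A.2) and $q\pi_k\le q_k$ for $k\ge1$ gives
$$|\partial_v\log q_j^V|\le3\beta|v|_\infty,\qquad M_j^V[v]\le C\beta^2|v|_\infty^2q_j^V,\qquad M^V[v]\le C\beta^2\sum_jq_j^Vv_j^2.\tag{A.4}$$

**Lemma A.4 (Stability).** *Suppose that $|\eta|_\infty\le\delta$, $V'\succeq0$, $\max_jV'_{jj}\le\delta^2$ and $\beta\delta\le c$. Let plain symbols denote values at $(V,x)$, and tildes values at $(V+V',x+\eta)$. Then*
$$\tfrac12q_j\le\tilde q_j\le2q_j,\qquad \tfrac12M_j\preceq\tilde M_j\preceq2M_j,$$
$$|\partial_v^2\tilde q_j-\partial_v^2q_j|\le C\beta\delta M_j[v],\qquad |\partial_v^2\tilde f-\partial_v^2f|\le C\delta M[v].$$

*Proof.* Call a smooth function $F$ *admissible* if $|F|\le1$, $(\partial_vF)^2\le H[v]$ and $|\partial_v^2F|\le H[v]$, everywhere and for all $v$.

*Step 1: Admissibility survives Gaussian smoothing.* For admissible $F$, put $R=(Fq_j)^V/q_j^V$ and $\mathsf n[v]=-\partial_v^2\log q_j^V$. We claim that
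$$|R|\le1,\qquad(\partial_vR)^2\le5\mathsf n[v],\qquad|\partial_v^2R|\le8\mathsf n[v].\tag{A.5}$$

On $|\tau|\le1/4$, the second derivative of $(x,\tau)\mapsto\log(1+\tau F(x))$ in direction $(v,u)$ is at most
$$\tfrac43\big(\tfrac14H[v]+2|u|H[v]^{1/2}\big)\le H[v]+\tfrac83u^2.$$
By (A.2), $q_j(1+\tau F)e^{-2\tau^2}$ is therefore jointly log-concave in $(x,\tau)$. By Prékopa's theorem, so is $q_j^V(1+\tau R)e^{-2\tau^2}$.

The Hessian of its logarithm at $\tau=0$ gives $(\partial_vR)^2\le(R^2+4)\mathsf n[v]$. Concavity in $x$ at $\tau=\pm1/4$ gives
$$\frac{\tau\partial_v^2R}{1+\tau R}\le\mathsf n[v]+\frac19(\partial_vR)^2.$$
This proves (A.5). By the product rule, it also follows that $|\partial_v^2(Fq_j)^V|\le CM_j^V[v]$.

*Step 2: The perturbations are admissible.* Let $\chi=\eta+G_{V'}$. For $u\in[0,1]$, put $Y_k=e^{\beta u\chi_k}$ and $\bar Y=\sum_{k=0}^d\pi_kY_k$. Then $q_j(x+u\chi)=q_j(x)Y_j\bar Y^{-1-a}$, and
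$$\partial_v\bar Y=\beta\sum_k\pi_k(v_k-\bar v)(Y_k-1),\qquad \partial_v^2\bar Y=\sum_k\pi_k\{\beta^2(v_k-\bar v)^2-H[v]\}(Y_k-1).$$
In any fixed $L^p$ norm with respect to $\chi$, we have $\|Y_k-1\|\le C\beta\delta$ and $\|\chi_j\|\le C\delta$. Jensen's inequality gives $\|\bar Y^{-1}\|\le C$. Minkowski's inequality gives
$$\|\bar Y-1\|\le C\beta\delta,\qquad\|\partial_v\bar Y\|\le C\beta\delta H[v]^{1/2},\qquad\|\partial_v^2\bar Y\|\le C\beta\delta H[v].$$
Define
$$F_j=\mathbb E[Y_j\bar Y^{-1-a}]_{u=1}-1,\qquad F_j'=\int_0^1\mathbb E[\chi_jY_j\bar Y^{-1-a}]\,du.$$
By Hölder's inequality, $F_j/(C\beta\delta)$ and $F'_j/(C\delta)$ are admissible.

Now $\tilde q_j-q_j=(F_jq_j)^V$ and $\tilde f-f=-\sum_j(F_j'q_j)^V$. Step 1 gives the bounds on $\tilde q_j$ and on the second derivatives. It also shows that $\partial_v\log q_j$ changes by at most $C\beta\delta\,\mathsf n[v]^{1/2}$, and $\partial_v^2\log q_j$ by at most $C\beta\delta\,\mathsf n[v]$. Since $M_j[v]=q_j\{(\partial_v\log q_j)^2+\mathsf n[v]\}$, the comparison of $\tilde M_j$ with $M_j$ follows. ∎

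**Lemma A.5 (Dilation).** *For all $V\succeq0$ and all $x$,*
$$\langle V,M^V(x)\rangle\le CL\,q^{V/(1+a)^2}(x)+C\beta e^{-L}.$$

*Proof.* By continuity, take $V$ nonsingular. By the mixture representation, it suffices to treat the indicator of one polyhedron in place of $\epsilon q_j$. We change variables so that the smoothing measure is the standard Gaussian measure $\gamma$.

Let $K$ be the resulting polyhedron, with nonempty interior and facets $F_1,\dots,F_k$, $k\le2d$. Let $\gamma_0=\gamma(K)$, and let $\gamma_l$ be the Gaussian surface measure of $F_l$. Let $z_0,z_1,\dots,z_k$ be the corresponding Gaussian centroids. We must show that
$$2\gamma_0|z_0|^2+\int_K(d-|z|^2)\,d\gamma\le CL\,\gamma((1+a)K)+Ce^{-2L}.\tag{A.6}$$
Mixing and summing over $j$ then gives the lemma.

Jensen's inequality, applied to $e^{z_l\cdot z}$, gives $|z_l|^2\le2\log(1/\gamma_l)$ for $l\ge0$. Let $o$ be the point of $K$ nearest the origin, and let $t_l$ be its distance to the hyperplane of $F_l$. Then $|o|\le|z_l|$, $t_l\le2|z_l|$ and $z_0\cdot o\ge0$. The divergence theorem, applied to $z-o$ times the Gaussian density, yields
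$$\int_K(d-|z|^2)\,d\gamma=\sum_{l\ge1}t_l\gamma_l-\gamma_0\,z_0\cdot o\le\sum_{l\ge1}t_l\gamma_l .$$

For $t_l>0$, consider the prism
$$\{z+uz_l+(a-u)o:\ z\in\operatorname{relint}F_l,\ 0<u<a\}\subset K+aK=(1+a)K.$$
These prisms are disjoint. Indeed, after subtracting $ao$, each such point lies on a ray from $o$ that leaves $K$ at $(z+uz_l)/(1+u)\in\operatorname{relint}F_l$.

The prism has height $at_l$, and $|uz_l+(a-u)o|\le a|z_l|$. By Jensen's inequality its measure is at least $at_l\gamma_le^{-2a|z_l|^2}\ge at_l\gamma_l^{1+4a}$. In the same way, $K+az_0\subset(1+a)K$ has measure at least $\gamma_0^{1+4a}$.

If $\gamma_l\ge e^{-4L}$, then $\gamma_l^{4a}\ge e^{-16}$ and $|z_l|^2\le8L$. These terms are therefore bounded by the first term on the right of (A.6). The terms with $\gamma_l<e^{-4L}$ contribute at most $Ce^{-2L}$ in total. ∎

For the last lemma, let $Z\sim N(0,\Sigma)$ with $\Sigma$ a nonsingular correlation matrix, and put $\Phi(y)=\mathbb P(Z\le y)$. Say that $v\in\mathcal L(\Lambda,w)$ if
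$$|v_j\pm v_k|\le\Lambda\sqrt{2(1\pm\Sigma_{jk})}+w\quad\text{for all }j,k\text{ and both signs}.$$

**Lemma A.6 (Second derivatives).** *Every $v\in\mathcal L(\Lambda,w)$ is within $|\cdot|_\infty$-distance $w$ of $\mathcal L(\Lambda,0)$. If $v\in\mathcal L(\Lambda,0)$, then*
$$|\partial_v\partial_{\mathbf 1}\Phi(y)|\le C\Lambda\big[L\,\mathbb P\{0<\max(Z-y)\le L^{-1/2}\}+e^{-10L}\big],\qquad|\partial_v^2\Phi(y)|\le C\Lambda^2L.$$

*Proof.* Write $Z_j=\nu_j\cdot z$ with unit vectors $\nu_j$, and regard $v$ as an odd function on $\{\pm\nu_j\}$. McShane's function $\min_{x'}\{v(x')+\Lambda|x-x'|\}$ is $\Lambda$-Lipschitz and within $w$ of $v$. Its odd part proves the first claim.

Write $\Phi_j$ and $\Phi_{jk}$ for partial derivatives, so that $\Phi_j\ge0$ and $\Phi_{jk}\ge0$ for $j\ne k$. Conditioning on $Z_j$ gives $\sum_k\Sigma_{jk}\Phi_{jk}=-y_j\Phi_j$. Eliminating $\Phi_{jj}$, we obtain
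$$\partial_v\partial_u\Phi=-\sum_jv_ju_jy_j\Phi_j+\frac12\sum_{j<k}\Phi_{jk}\big\{(1-\Sigma_{jk})(v_j+v_k)(u_j+u_k)-(1+\Sigma_{jk})(v_j-v_k)(u_j-u_k)\big\}.$$
Taking $u=\mathbf 1$ and $u=v$ shows that it suffices to bound
$$\sum_j|y_j|\Phi_j+\sum_{j<k}\Phi_{jk}(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}$$
by a constant times the bracket in the statement.

Let $K=\{z:\nu_j\cdot z\le y_j\text{ for all }j\}$. Let $\gamma_{jk}$ be the Gaussian surface measure of its ridge $(j,k)$, and let $\vartheta_{jk}$ be the angle between $\nu_j$ and $\nu_k$. Then $\Phi_{jk}=\gamma_{jk}/\sin\vartheta_{jk}$, so the $(j,k)$ term is at most $\vartheta_{jk}\gamma_{jk}$.

Facets and ridges whose affine hulls are farther than $5\sqrt L$ from the origin contribute at most $Ce^{-10L}$ in total. To the relative interior of each remaining face, add all nonzero vectors of its normal cone of length at most $L^{-1/2}$. The resulting sets are disjoint, by uniqueness of the nearest point of $K$. They lie in the event $\{0<\max(Z-y)\le L^{-1/2}\}$.

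These additions decrease the Gaussian density by at most a factor $e^6$. So a facet gives a set of measure at least $c\Phi_jL^{-1/2}\ge c|y_j|\Phi_j/(5L)$, and a ridge gives a set of measure at least $c\vartheta_{jk}\gamma_{jk}/L$. Summing proves the claim. ∎

### A.2. Proofs for Section 4

**Proof of Theorem 4.1.** Put $L=\log(ed/\delta)$, $\Sigma_i=\operatorname{Cov}\xi_i$ and $\Sigma=\sum_i\Sigma_i$. We take
$$\lambda=\pm K\delta,\qquad\beta=\kappa/(K\delta),$$
where $K\ge1$ is large and $\kappa$ is small. Thus $\beta\delta\le|\lambda|\beta=\kappa$ and $d,\beta\le e^L$. The constants $C$ in Steps 1–3 do not depend on $K$ or $\kappa$.

We first bound $\Delta(W,Z)$. For this we may assume that $\Sigma$ is nonsingular: add a small Rademacher vector, rescale, and pass to the limit.

Let $Z$ be independent of $W$, and put
$$\tau=\sqrt{1-t},\qquad T_t=\tau W+\sqrt t\,Z,\qquad Q^*=\sup_{t\in[0,1]}Q(T_t).$$
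Fix $y$ and set $x_t=\tau W-y$. In this proof, $f_t,q_j,q,I_j,M_j,I,M$ carry the superscript $t\Sigma$.

*Step 1: The shifted test function.* Let $\varphi(z)=\log(1+e^{4L}z)$. Then
$$0\le\varphi(q_j)\le6L,\qquad \vartheta_j:=q_j\varphi'(q_j)\in[0,1],\qquad (1-\vartheta_j)q_j\le e^{-4L}.\tag{A.7}$$
Given $t$ and $x$, define $x'$ by
$$x'_j=x_j+\lambda\varphi(q_j(x')),\qquad j=1,\dots,d.\tag{A.8}$$
By (A.4), the right side is $3\kappa$-Lipschitz in $x'$ for $|\cdot|_\infty$. For $\kappa\le1/6$, the solution is therefore unique, continuously differentiable in $(t,x)$, and $2$-Lipschitz in $x$. It satisfies $|x'-x|_\infty\le6|\lambda|L\le\epsilon$.

Put $\Psi(z)=\int_0^zu\varphi'(u)\,du\in[0,z]$, and define
$$F_t(x)=f_t(x')+\lambda\sum_j\Psi(q_j(x')).$$
Since $dx'_j=dx_j+\lambda\,d\varphi(q_j(x'))$, the terms containing $d\varphi$ cancel in $dF$. Hence
$$\nabla F_t(x)=\nabla f_t(x'),\qquad\partial_tF_t(x)=\tfrac12\langle\Sigma,\nabla^2f_t(x')\rangle.$$
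From now on, $x'$ denotes the solution at $x=x_t$. Then
$$2\frac d{dt}\mathbb EF_t(x_t)=\mathbb E\langle\Sigma,\nabla^2f_t(x')\rangle-\tau^{-1}\mathbb E\,W\cdot\nabla f_t(x').\tag{A.9}$$

By Lemma A.3 and monotonicity, for every real $u$,
$$\epsilon q(x'-u\mathbf 1)\le2\{f_t(x_t-(u+\epsilon)\mathbf 1)-f_t(x_t-(u-2\epsilon)\mathbf 1)\}.$$
Consequently,
$$\mathbb Eq(x'-u\mathbf 1)\le6Q^*,\qquad\mathbb E|F_t(x_t)-f_t(x_t)|\le18|\lambda|LQ^*.\tag{A.10}$$

*Step 2: Two Stein expansions.* Fix $i$ and write $\xi=\xi_i$. Let $x^i$ solve (A.8) at $x=x_t-\tau\xi$, so that $x^i$ is independent of $\xi$. Write $x'-x^i=\tau w$ with $w=\xi+e$. Then $|w|_\infty\le2\delta$ and
$$e_j=\lambda\tau^{-1}\{\varphi(q_j(x'))-\varphi(q_j(x^i))\}.$$
In this step, functions without an argument are evaluated at $x^i$. Lemma A.4 applies on the whole segment from $x^i$ to $x'$.

The mean value theorem gives $q_je_j^2\le C\lambda^2M_j[w]$. By (A.4), $M[e]\le C\kappa^2M[w]$. Since $M[w]\le2M[\xi]+2M[e]$, for small $\kappa$ we get
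$$M[w]\le4M[\xi],\qquad M[e]\le C\kappa^2M[\xi].\tag{A.11}$$

Next, $|\partial_w^2\varphi(q_j)|\le2M_j[w]/q_j$ at every point. Taylor's formula therefore gives
$$e_j=\lambda\vartheta_j\,\partial_\xi\log q_j+\lambda\varrho_j,\qquad|\varrho_j|\le|\partial_e\log q_j|+CM_j[w]/q_j .$$
By (A.4), $M_j[w]\le C\kappa^2q_j$. With (A.11), this yields $\sum_jq_j\varrho_j^2\le C\kappa^2M[\xi]$. By Cauchy–Schwarz,
$$\nabla^2f_t[\xi,e]=-\sum_je_j\partial_\xi q_j=-\lambda\sum_j\vartheta_jI_j[\xi]+O(|\lambda|\kappa M[\xi]).$$

If a symmetric form satisfies $|B[v]|\le M[v]$ for all $v$, then $|B[v,w]|^2\le M[v]M[w]$. Using this with Lemma A.4 and (A.11), we obtain
$$\tau^{-1}\xi\cdot\{\nabla f_t(x')-\nabla f_t(x^i)\}=\partial_\xi^2f_t-\lambda\sum_j\vartheta_jI_j[\xi]+O((\delta+|\lambda|\kappa)M[\xi]),$$
$$\tau^{-1}\xi\cdot\{\nabla q(x')-\nabla q(x^i)\}=\partial_\xi^2q+O(\kappa M[\xi]).$$

Define
$$\mathcal I=\sum_i\mathbb E\langle\Sigma_i,I(x^i)\rangle,\qquad\mathcal M=\sum_i\mathbb E\langle\Sigma_i,M(x^i)\rangle.$$
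Take expectations in the two expansions and sum over $i$. The terms $\xi_i\cdot\nabla f_t(x^i)$ and $\xi_i\cdot\nabla q(x^i)$ have mean zero. By (A.4), (A.7) and $\sum_i\mathbb E|\xi_i|_\infty^2\le d$, replacing every $\vartheta_j$ by $1$ costs at most $9|\lambda|d^2\beta^2e^{-4L}\le9|\lambda|$. By Lemma A.4, replacing $x^i$ by $x'$ in $\langle\Sigma_i,\nabla^2f_t(x^i)\rangle$ costs at most $C\delta\mathcal M$ in total. Thus (A.9) becomes
$$2\frac d{dt}\mathbb EF_t(x_t)=\lambda\mathcal I+O\big(|\lambda|(K^{-1}+\kappa)\mathcal M+|\lambda|\big).\tag{A.12}$$

Since $\nabla^2q=2I-M$, the second expansion gives $\tau^{-1}\mathbb E\,\partial_Wq(x')=2\mathcal I-\mathcal M+O(\kappa\mathcal M)$. For small $\kappa$, therefore,
$$\mathcal M\le4\mathcal I+2\tau^{-1}\mathbb E|\partial_Wq(x')|.\tag{A.13}$$

*Step 3: Bounding $\partial_Wq$.* We show that
$$\mathbb E|\partial_Wq(x')|\le C(LQ^*+1)\,t^{-1/2}.\tag{A.14}$$

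By Bernstein's inequality, $W\in\mathcal L(5\sqrt L,16\delta L)$ outside an event of probability at most $4d^2e^{-12L}$. Since $|\partial_Wq|\le3\beta^2|W|_\infty$ and $\mathbb E|W|_\infty^2\le d$, that event contributes at most $C$.

Off that event, Lemma A.6 gives $W=v+v'$ with $v\in\mathcal L(5\sqrt L,0)$ and $|v'|_\infty\le16\delta L$. By (A.4), $|\partial_{v'}q|\le CLq$. By (A.10), this part contributes at most $CLQ^*$.

For $v$, we use $f_t(x)=\mathbb E\Phi(-(x+\zeta)/\sqrt t)$ and $q=-\partial_{\mathbf 1}f_t$. Lemma A.6 gives
$$|\partial_vq(x')|\le\frac{CL^{3/2}}t\int_0^{\sqrt{t/L}}q(x'-u\mathbf 1)\,du+C\sqrt L\,\min\{e^{-10L}/t,\ \beta^2\}.$$
The minimum may be inserted because $|\partial_vq|\le C\beta^2\sqrt L$ in any case. It is at most $\beta e^{-5L}t^{-1/2}\le e^{-4L}t^{-1/2}$. Now (A.10) proves (A.14).

*Step 4: Conclusion.* Choose $K$ large and $\kappa$ small, so that the error in (A.12) is at most $|\lambda|\mathcal M/4+C|\lambda|$. By (A.13), the terms containing $\mathcal I$ cancel, and (A.14) gives
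$$\operatorname{sign}(\lambda)\frac d{dt}\mathbb EF_t(x_t)\ge-\frac{C|\lambda|(LQ^*+1)}{\sqrt{t(1-t)}}.$$
Integrate over $[t_0,1]$ and apply (A.10) at both ends. Using both signs of $\lambda$, we get for every $t_0\in[0,1]$
$$\Delta(T_{t_0},Z)\le C|\lambda|(LQ^*+1)\le C\kappa\epsilon(Q^*+1),$$
where $C$ is still independent of $\kappa$.

Lemmas A.1 and A.3 give $Q(Z)\le2\mathbb E|Z|_\infty$. Hence (A.3) yields $Q^*\le4\mathbb E|Z|_\infty+C\kappa(Q^*+1)$. We have $Q^*\le\beta<\infty$ and $\mathbb E|Z|_\infty\ge\sqrt{2/\pi}$, so a small $\kappa$ gives $Q^*\le C\mathbb E|Z|_\infty$.

Therefore $\Delta(W,Z)\le C\epsilon\,\mathbb E|Z|_\infty$. The second inequality in (A.3) completes the proof, since $\epsilon=K\delta L/\kappa$. ∎

**Proof of Proposition 4.2.** Take $\beta=\kappa/\delta$ with $\kappa$ small. For $u\in[0,1]$, put $V_u=(1-u)V+u\hat V$ and $T_{u,t}=A+G_{tV_u}$. Let $V_u^\alpha$ be obtained from $V_u$ by deleting from $\hat V$ all terms with $J_{\alpha'}\cap J_\alpha\ne\emptyset$. Then $(A_\alpha,V_u^\alpha)$ is independent of $v_\alpha$. By (a), $V_u-V_u^\alpha$ is positive semidefinite with diagonal entries at most $\delta^2$.

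Write $S_\alpha=v_\alpha v_\alpha^T$, $\bar S_\alpha=\mathbb ES_\alpha$ and $M_\alpha=M^{V_u^\alpha}(A_\alpha-y)$. By independence,
$$\frac d{du}\mathbb Ef^{V_u}(A-y)=\frac12\sum_\alpha\mathbb E\big\langle S_\alpha-\bar S_\alpha,\ \nabla^2f^{V_u}(A-y)-\nabla^2f^{V_u^\alpha}(A_\alpha-y)\big\rangle .$$
Apply Lemma A.4 on the event $\{|A-A_\alpha|_\infty\le\delta\}$, and (A.4) on its complement. The derivative is then at most
$$C\delta\sum_\alpha\mathbb E\langle S_\alpha+\bar S_\alpha,M_\alpha\rangle+Cb$$
in absolute value.

Independence also gives $\mathbb E\langle S_\alpha,M_\alpha\rangle=\mathbb E\langle\bar S_\alpha,M_\alpha\rangle$. We may therefore replace $S_\alpha+\bar S_\alpha$ by $2\{uS_\alpha+(1-u)\bar S_\alpha\}$. These matrices sum to $2V_u$. Using Lemma A.4 again to replace $M_\alpha$ by $M^{V_u}(A-y)$, and then Lemma A.5, we obtain
$$\Big|\frac d{du}\mathbb Ef^{V_u}(A-y)\Big|\le C\delta\,\mathbb E\langle V_u,M^{V_u}(A-y)\rangle+Cb\le C\delta L\,Q(T_{u,(1+a)^{-2}})+C(e^{-L}+b).$$

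The same argument applies to the vectors $\sqrt t\,v_\alpha$. Put $Q^*=\sup_{u,t}tQ(T_{u,t})\le\beta$. Since $(1+a)^2\le4$ and $\delta L=\kappa\epsilon$,
$$t\,\Delta(T_{u,t},T_{0,t})\le C\kappa\epsilon Q^*+C(e^{-L}+b).$$
By (b) and Lemma A.3, $t\epsilon Q(T_{0,t})\le2\lceil1/\kappa\rceil\omega_0$. For a small absolute constant $\kappa$, the first inequality in (A.3) now gives $\epsilon Q^*\le C(\omega_0+e^{-L}+b)$. The second inequality in (A.3), with $u=t=1$, completes the proof. ∎

### A.3. Proofs for Section 3

In the proofs of the upper bounds, we replace $h$ by $h-\theta$. This at most doubles $D$, and the event $\hat N=0$ is negligible. We may assume that the bound being proved is smaller than a suitable constant $c$. Put
$$L=\log(dm),\qquad\sigma^2=\min_j\Gamma_{h,jj},\qquad\varpi_0=\frac{DL^{3/2}}{\sigma\sqrt m}.$$
We use the standard inequalities $r\Gamma_g\preceq\Gamma_h$ and $\operatorname{Cov}U_n\preceq(r/n)\Gamma_h$. The first gives $s_n^2\le(r+1)\sigma^2/m$. Under (B), it follows that
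$$L^{3/2}/\sqrt m\le\varpi_0\le C\varpi.$$
In particular, $m$ is large, $L^3\le cm$ and $e^{-L}\le\varpi_0$.

**Proof of Theorem 3.1.** Steps 1–4 assume (B).

*Step 1: Conditioning on the data.* Let $W=N^{-1}\sum_\iota Z_\iota h_\iota$. Given the data, $W-U_n$ is a sum of independent centered vectors bounded by $2D/N$. Its conditional covariance is
$$\hat V=\frac{1-p_n}{N|I|}\sum_\iota h_\iota h_\iota^T\qquad\text{or}\qquad\hat V=\frac1{2N|I|^2}\sum_{\iota,\iota'}(h_\iota-h_{\iota'})(h_\iota-h_{\iota'})^T,\tag{A.15}$$
for Bernoulli sampling and sampling with replacement, respectively.

Chernoff bounds for means hold for $U$-statistics with $\lfloor n/r\rfloor$ in place of $n$ [11, Section 5]. Hence, outside an event of probability at most $3d\exp(-cn\sigma^2/D^2)\le Ce^{-L}$, we have
$$U_n(h_j^2)\ge\Gamma_{h,jj}/2\quad\text{and}\quad|U_{n,j}|\le\sigma/2\quad\text{for all }j.$$
In both schemes this gives $\hat V_{jj}\ge\sigma^2/(4N)$. Applying (4.1) conditionally, with $x=4D/(\sigma\sqrt m)$, we obtain
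$$\rho_0(W,U_n+G_{\hat V})\le C\varpi_0.\tag{A.16}$$

Let $V=\mathbb E\hat V$. The difference $\Gamma_h/N-V$ equals $\Gamma_h/|I|$ or $\operatorname{Cov}(U_n)/N$. Thus $\Gamma_h/(2N)\preceq V\preceq\Gamma_h/N$.

*Step 2: The complete statistic.* For $t\in(0,1]$, put $\Sigma_{(t)}=r^2\Gamma_g/n+tV$. Its diagonal entries are at least $ts_n^2/2$. By Lemma A.2 with $l=2$ and a union bound,
$$\Big|U_n-\frac rn\sum_ig(X_i)\Big|_\infty\le CDL/n$$
with probability at least $1-Ce^{-L}$. Apply (4.1) to $\frac rn\sum_ig(X_i)+G_{tV}$, and then use (A.1). This gives
$$\rho_0(U_n+G_{tV},G_{\Sigma_{(t)}})\le C\varpi/\sqrt t.\tag{A.17}$$

*Step 3: The random covariance.* We apply Proposition 4.2 to (A.15) with $A=U_n$. The sets $J_\alpha$ are $\iota$ or $\iota\cup\iota'$. Let $A_\alpha$ be obtained by deleting from $U_n$ all terms that meet $J_\alpha$.

A given index belongs to a fraction $r/n$ of the members of $I$. Hence $|A-A_\alpha|_\infty\le CD/n$, and the sum in (a) is at most $CD^2/(nN)$. With $\delta=CD/m$, condition (a) holds and $b=0$. By (A.17) and Lemma A.1, condition (b) holds with $\omega_0=C\varpi$. Therefore
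$$\rho_0(U_n+G_{\hat V},U_n+G_V)\le C\varpi.$$

The matrix $\Sigma_n-\Sigma_{(1)}$ is positive semidefinite, with diagonal entries at most $CD^2/m^2$. So $G_{\Sigma_n}$ and $G_{\Sigma_{(1)}}$ can be coupled to within $CD\sqrt L/m$, with probability at least $1-e^{-L}$. Combining these facts with (A.1), (A.16) and (A.17) gives $\rho_0(W,G_{\Sigma_n})\le C\varpi$.

*Step 4: Normalization.* We have $U'_{n,N}=(N/\hat N)W$. With probability at least $1-C\varpi$, Bernstein's inequality gives $|N/\hat N-1|\le C\sqrt{L/N}$, and Step 3 gives $|W_j|\le C\sqrt{L\Sigma_{n,jj}}$ for all $j$. In standardized coordinates, $U'_{n,N}$ and $W$ then differ by at most $CL/\sqrt N$. By (A.1), this costs at most $CL^{3/2}/\sqrt N\le C\varpi_0$. The theorem is proved under (B).

*Step 5: Sub-exponential kernels.* Write $h=h'+h''$, where $h'_j$ is the centered version of $h_j1\{|h_j|\le2rD\log m\}$. Put $k_j=|h_j|1\{|h_j|>2rD\log m\}$. By (C2),
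$$\mathbb Ee^{k_j/(2D)}\le1+2m^{-r}.$$
It follows that $\mathbb Ek_j$ and $\|h_j''\|_2$ are at most $CD/m$. Note also that $N\le m^r$.

The number of sampled sets containing a given index, counted with multiplicity, has a binomial distribution with mean $rN/n$. It is at least $l$ with probability at most $(erN/(nl))^l$. So, with probability at least $1-C/m$, all these numbers are at most $C(N/n+\log m)$, and $N/2\le\hat N\le2N$.

Condition on such a design. Greedy coloring splits the sampled sets into at most $\chi$ classes of pairwise disjoint sets, where $\chi\le C(N/n+\log m)$. Hölder's inequality gives
$$\mathbb E\exp\Big\{\sum_\iota Z_\iota k_{j,\iota}/(2D\chi)\Big\}\le(1+2m^{-r})^{\hat N}\le e^4 .$$
By Markov's inequality and a union bound, the incomplete $U$-statistic with kernel $h''$ is at most $CD(\log m)L/m$ in $|\cdot|_\infty$, with probability at least $1-C/m$.

Take jointly Gaussian approximating vectors for the pair $(h',h'')$. The vector for $h''$ has standard deviations at most $CDm^{-3/2}\le s_n/2$. Thus $s_n(h')\ge s_n/2$. Moreover, the Gaussian vectors for $h$ and $h'$ are within $CDL/m$ of each other, with probability at least $1-e^{-L}$. Apply the bounded case to $h'$, with $4rD\log m$ in place of $D$, and then apply (A.1) twice. ∎

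**Proof of Theorem 3.3.** Since $s\le C/\sqrt m$, the assumption $\varpi\le c$ forces $m$ and $d$ to be large, with $\log^3d\le m$. Let $d_1=\lfloor\sqrt d\rfloor$ and $p=c_1(\log d)/m$, where $c_1$ is small.

Let each observation consist of independent Rademacher variables $\varepsilon_1,\dots,\varepsilon_{d_1}$ and independent Bernoulli$(p)$ variables $\eta_2,\dots,\eta_{d_1}$. Define
$$\psi_a=\mu\sum_{i=1}^r\varepsilon_a(x_i)+\prod_{i=1}^r\varepsilon_a(x_i),\qquad\chi_1=0,\qquad\chi_l=B\sum_{i=1}^r\{p-\eta_l(x_i)\}\quad(l\ge2).$$
The coordinates of $h$ are $\psi_a+\chi_l$ for $a,l\le d_1$, repeated as needed to reach dimension $d$.

Take $B=D/(4r)$ in case (B), and $B=D\log(1/p)/(4r)$ in case (C2). Since $\|\eta_l\|_{\psi_1}=1/\log(1+1/p)$, the chosen condition holds. Also $\theta=0$, $s_n=s$ and $\Gamma_{g,jj}\ge\mu^2$. We have $\mathbb E|h_j|^{2+k}\le C+CB^{2+k}p$. This is at most $D^k$ for $k=1,2$, because $D\ge C$, $\varpi\le c$ and $\log m\le\gamma^{-1}\log d$. So (C1) holds.

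The maximum of the Gaussian vector is $S_1+S_2$, with independent terms. Here $S_1$ is the maximum of $d_1$ independent $N(0,s^2)$ variables. The term $S_2$ is the maximum of $0$ and $d_1-1$ independent centered Gaussian variables with variances at least $B^2p/m$.

Let $F$ be the distribution function of $S_1$ and $t$ its median. Then $F'\le C\sqrt{\log d}/s$ everywhere. The formula for the density of an i.i.d. maximum gives $F'\ge c\sqrt{\log d}/s$ on $[t-s/\sqrt{\log d},t]$.

Put $u=rBp$. With probability at least $1/2$, we have $S_2\ge c\sqrt{c_1}\,B(\log d)/m$. For any fixed $K$, this exceeds $(K+1)u$ if $c_1$ is small enough. The assumption $\varpi\le c$ ensures that $Ku\le s/\sqrt{\log d}$. For a large constant $K$, therefore,
$$\mathbb P(S_1+S_2\le t+u)\le\tfrac12F(t+u)+\tfrac12F(t-Ku)\le F(t)-u\sqrt{\log d}/s.$$

On the other hand, $\chi_l\le u$ pointwise. Hence $\max U'_{n,N}\le t+u$ whenever the coordinates with $l=1$ are all at most $t$. Write $\rho$ for the distance in the theorem. Applying its definition to these two events gives
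$$F(t)-\rho\le\mathbb P(\max U'_{n,N}\le t+u)\le F(t)-u\sqrt{\log d}/s+\rho.$$
Thus $2\rho\ge u\sqrt{\log d}/s\ge c\varpi$. ∎

**Proof of Theorem 3.4.** Assume (B) first. For $N\le n$, the claim follows from Theorem 3.1. Let $N>n$, so that $m=n$. Put $\varepsilon^2=N/n^k$ and $\varpi_1=\varpi_0+\varepsilon^2L^{k+1}$, which we may assume is small. Steps 1 and 4 of the proof of Theorem 3.1 apply without change. We replace Steps 2 and 3.

*Step 2′.* We show that
$$\rho_0(U_n+G_{tV},G_{tV})\le C\varpi_1/t\qquad(0<t\le1).\tag{A.18}$$
The argument uses only $V\succeq\Gamma_h/(2N)$, so by approximation we may take $V$ nonsingular. Put $v_j=U_{n,j}/\sqrt{V_{jj}}$, and use Lemma A.6 with the correlation matrix of $V$.

Apply Lemma A.2, with $l=k$ and $x=CL$, to the kernels $h_j/\sqrt{V_{jj}}\pm h_{j'}/\sqrt{V_{j'j'}}$. With probability at least $1-Cn^{-r-1}$, we have $v\in\mathcal L(\Lambda,w)$, where
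$$\Lambda=C\varepsilon L^{k/2},\qquad w=\frac{CD\varepsilon L^{(k+1)/2}}{\sigma\sqrt n}\le\frac{CD}{\sigma\sqrt n}.$$
Lemma A.1 gives $\sum_j\Phi_j\le C\sqrt L$. On this event, Lemma A.6 and Taylor's formula therefore yield
$$\big|\Phi(y-v/\sqrt t)-\Phi(y)+\partial_v\Phi(y)/\sqrt t\big|\le C(\Lambda^2L+w\sqrt L)/t\le C\varpi_1/t.$$
Off this event, the left side is at most $CD\sqrt{NL}/(\sigma\sqrt t)$, and its contribution is at most $C\varpi_0/t$. Since $\mathbb Ev=0$, (A.18) follows.

*Step 3′.* Take $A_\alpha$ as before, and now let $\delta=CD/\sqrt{nN}$. Condition (a) still holds. Group the terms of $U_n-A_\alpha$ according to $J=\iota\cap J_\alpha$, and condition on the observations indexed by $J_\alpha$.

A group with $|J|=i$ is $O(n^{-i})$ times a $U$-statistic in the remaining observations. Its Hoeffding components of order below $k-i$ vanish. By Lemma A.2 for $i<k$, and by boundedness for $i\ge k$,
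$$|U_n-A_\alpha|_\infty\le CDn^{-1}(L/n)^{(k-1)/2}=\frac{CD\varepsilon L^{(k-1)/2}}{\sqrt{nN}}\le\delta$$
with probability at least $1-Cn^{-2}$. Since $\sum_\alpha b_\alpha^2\le2D^2/N$, we get $b\le C/n$. By (A.18) and Lemma A.1, condition (b) holds with $\omega_0=C\varpi_1$. Proposition 4.2, (A.16) and (A.18) give $\rho_0(W,G_V)\le C\varpi_1$.

It remains to replace $V$ by $\Gamma_h/N$. For Bernoulli sampling, this is a rescaling by $\sqrt{1-p_n}$. By (A.1) in standardized coordinates, it costs at most $Cp_nL+e^{-L}\le C\varpi_1$. For sampling with replacement, $\Gamma_h/N-V$ has diagonal entries at most $C\delta^2$, and (A.1) gives a cost of at most $C\varpi_0$.

Under (C2), truncate $h$ at $KD\log(dn)$. Then subtract the Hoeffding components of order below $k$ from the truncated kernel. The result $h'$ is degenerate of order $k-1$ and bounded by $CKD\log(dn)$. Since $h$ is itself degenerate, $\|h_j-h'_j\|_2\le CD(dn)^{-K/4}$.

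Choose $K$ large in terms of $r$. By Markov's inequality, with probability at least $1-C/n$ the incomplete statistics for $h$ and $h'$ differ by at most $D/\sqrt{nN}$ in $|\cdot|_\infty$. The same holds for their jointly Gaussian counterparts. The bounded case and (A.1) complete the proof. ∎

## References

1. Arcones, M. A. and Giné, E. (1993). Limit theorems for $U$-processes. *Ann. Probab.* 21, 1494–1542.
2. Aronow, P. M. and Lopatto, P. (2026). Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.
3. Cai, L. and Hu, Q. (2026). Approximation theorems for high-dimensional canonical $U$-statistics: Gaussian chaos and phase transition. arXiv:2609.20529.
4. Chen, X. and Kato, K. (2019). Randomized incomplete $U$-statistics in high dimensions. *Ann. Statist.* 47, 3127–3156. arXiv:1712.00771.
5. Chernozhukov, V., Chetverikov, D. and Kato, K. (2015). Comparison and anti-concentration bounds for maxima of Gaussian random vectors. *Probab. Theory Related Fields* 162, 47–70.
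6. Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Central limit theorems and bootstrap in high dimensions. *Ann. Probab.* 45, 2309–2352.
7. Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2022). Improved central limit theorem and bootstrap approximations in high dimensions. *Ann. Statist.* 50, 2562–2586.
8. Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
9. Chernozhukov, V., Chetverikov, D. and Koike, Y. (2023). Nearly optimal central limit theorem and bootstrap approximations in high dimensions. *Ann. Appl. Probab.* 33, 2374–2425.
10. Gao, Z. and Zhang, W. (2026). Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.
11. Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58, 13–30.
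12. Imai, S. and Koike, Y. (2025). Gaussian approximation for high-dimensional $U$-statistics with size-dependent kernels. arXiv:2504.10866.
13. Janson, S. (1984). The asymptotic distributions of incomplete $U$-statistics. *Z. Wahrsch. Verw. Gebiete* 66, 495–505.
14. Leung, D. (2024). Berry–Esseen theorems for the asymptotic normality of incomplete $U$-statistics with Bernoulli sampling. arXiv:2406.05394.
15. Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
16. Nazarov, F. (2003). On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. In *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. 1807, 169–187.
17. Prékopa, A. (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34, 335–343.
18. Song, Y., Chen, X. and Kato, K. (2019). Approximating high-dimensional infinite-order $U$-statistics: statistical and computational guarantees. *Electron. J. Stat.* 13, 4794–4848.
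19. Sturma, N., Drton, M. and Leung, D. (2022). Testing many constraints in possibly irregular models using incomplete $U$-statistics. arXiv:2208.11756.
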